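\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HH}{H\!H}
\newcommand{\HHs}{H\!H_{\mathrm{sg}}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\RH}{\widehat{\mathbb{H}}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\oP}{\overline{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\head}[1]{\par\vspace{3mm}\noindent{\bf #1}\ }
\newcommand{\finproof}{\hfill$\square$\par\vspace{2mm}}

\title{Rabinowitz Loop Homology and Tate--Hochschild Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
F\'elix, Thomas and Vigu\'e-Poirrier identified the rational loop homology of a 1-connected closed manifold $M$ with the Hochschild cohomology of its cochain algebra. We extend this isomorphism to the algebra that contains both the loop product and the Goresky--Hingston product. Over every field, the Rabinowitz loop homology of $M$ is isomorphic to the Tate--Hochschild cohomology of $C^*(M)$, as conjectured by Rivera and Wang. The comparison of the two string products with the Yoneda product holds over any commutative ring. Over the rationals, the whole algebra is computed by an explicit construction on the minimal model of $M$.
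\end{abstract}

\vspace{3mm}\noindent{\bf AMS Classification}: 55P50, 16E40, 55P62, 53D40, 18G80

\vspace{2mm}\noindent{\bf Key words}: Loop homology, Goresky--Hingston product, Rabinowitz Floer homology, singular Hochschild cohomology, minimal model.

\section{Introduction and preliminaries}

Let $M$ be a smooth closed oriented manifold, 1-connected and of dimension $m\geq 2$, and let $LM$ be its space of free loops. We write $\chi$ for the Euler characteristic of $M$, $k$ for a commutative ring of coefficients, and $A=C^*(M;k)$ for the algebra of singular cochains. Two products are attached to $LM$. The {\sl loop product} of Chas and Sullivan \cite{CS} makes $\bH_*(LM)=H_{*+m}(LM)$ a commutative graded algebra. The {\sl Goresky--Hingston product} \cite{GH},
$$H^p(LM,M)\otimes H^q(LM,M)\to H^{p+q+m-1}(LM,M)\,,\qquad u\otimes v\mapsto u\circledast v\,,$$
is dual to the operation that cuts a loop where it returns to its base point.

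For $k=\mathbb Q$, F\'elix, Thomas and Vigu\'e-Poirrier \cite{FTV} computed the first product from the minimal model of $M$, and constructed an isomorphism of algebras
$$\bH_*(LM)\cong \HH^{-*}(A,A)\,.$$
Such an isomorphism exists over every field (\cite{CJ}, \cite{Mo}). In characteristic zero it can be chosen to respect the Batalin--Vilkovisky operators \cite{FT}.

Each side of this isomorphism maps to a larger algebra. On the geometric side it is the {\sl Rabinowitz loop homology} $\RH_*(LM)$ of Cieliebak, Hingston and Oancea \cite{CHO1}. This is the Rabinowitz Floer homology of the unit cotangent bundle of $M$, shifted by $m$, with the usual twist by $w_2(M)$ and with the pair-of-pants product. It contains the Goresky--Hingston algebra, and it lies in an exact sequence
\begin{equation}\label{les}
\cdots\to H^{-i-m}(LM)\stackrel{\varepsilon}{\to}\bH_i(LM)\stackrel{\iota}{\to}\RH_i(LM)\stackrel{\pi}{\to}H^{1-i-m}(LM)\to\cdots
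\end{equation}
Here $\iota$ is multiplicative, and $\varepsilon$ vanishes except for the map $H^0(LM)\to H_0(LM)$, which is multiplication by $\chi$. We put $\overline{\bH}_*(LM)=\operatorname{coker}\varepsilon$ and $\oH^*(LM)=\ker\varepsilon$. The product $\circledast$ extends canonically to $\oH^*(LM)$ (\cite{CHO2}; see Section 3.2).

On the algebraic side it is the {\sl Tate--Hochschild}, or singular Hochschild, cohomology
$$\HHs^*(A,A)=\Hom^*_{\mathsf D(A^e)/\Perf(A^e)}(A,A)\,,\qquad A^e=A\otimes A^{op}\,,$$
with the Yoneda product. Here $\mathsf D(A^e)$ is the derived category of bimodules and $\Perf(A^e)$ is the thick subcategory generated by $A^e$. Replacing $\mathsf D(A^e)$ by any thick subcategory that contains $A$ and $A^e$, such as the bounded derived category, gives the same algebra.

Rivera and Wang computed these groups over $\mathbb Q$ and conjectured that their product is the Floer product (\cite{RW}, Introduction). The same expectation is expressed in \cite{CHO1}. We prove it for all $M$ and in all characteristics.

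\head{Theorem A.} {\sl Let $k$ be any field. There are isomorphisms of graded algebras $\Phi$ and $\widehat\Phi$ for which the diagram
$$\begin{array}{ccc}
\bH_*(LM)&\stackrel{\Phi}{\longrightarrow}&\HH^{-*}(A,A)\\
{\scriptstyle\iota}\downarrow&&\downarrow\\
\RH_*(LM)&\stackrel{\widehat\Phi}{\longrightarrow}&\HHs^{-*}(A,A)
\end{array}$$
commutes, the right-hand map being the canonical one.}

\vspace{3mm}
The closest earlier results concern the Goresky--Hingston product with real coefficients. Naef and Willwacher \cite{NW} computed it from a Poincar\'e duality model of $M$, by means of a real model of the configuration space of two points; see also \cite{NRW}. Rivera and Wang (\cite{RW}, \cite{RW2}) showed that this algebraic product is a part of the Yoneda product. That route needs differential forms and a Frobenius model. Rivera and Takeda \cite{RT} have a different model for both string products, whose input is a triangulation with its local intersection pairing rather than the algebra $A$.

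Theorem A follows from a purely topological statement, valid over $\mathbb Z$ and over any other ring. In it, $\Phi(x)$ also denotes the image of $\Phi(x)$ in $\HHs^*(A,A)$.

\head{Theorem B.} {\sl Let $k$ be any commutative ring. There are an isomorphism of algebras $\Phi:\bH_*(LM)\to\HH^{-*}(A,A)$, a linear map $\sigma:\oH^*(LM)\to\HHs^{*+m-1}(A,A)$ and a linear form $\tr$ on $\HHs^{2m-1}(A,A)$ with the following properties.

a) The maps $\Phi$ and $\sigma$ induce an isomorphism
$$\overline{\bH}_{-*}(LM)\oplus\oH^{*-m+1}(LM)\stackrel{\cong}{\longrightarrow}\HHs^*(A,A)\,.$$

b) $\sigma(u)\sigma(v)=\sigma(u\circledast v)$, except possibly when $m=2$ and $|u|=|v|=0$. In particular, $\sigma$ always embeds the Goresky--Hingston algebra $H^*(LM,M)$ as a subalgebra.

c) $\tr(\Phi(x)\Phi(x'))=0$, $\tr(\sigma(u)\sigma(v))=0$, and $\tr(\sigma(u)\Phi(x))$ is the Kronecker pairing $\langle u,x\rangle$.}

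\vspace{3mm}
The model of \cite{FTV} extends as well. Let $(\land V,d)$ be the minimal Sullivan model of $M$, let $\land V'$ be a second copy, and put $B=\land V\otimes\land V'$. Let $\mathbf P=B\otimes\land\bar V$, with $\bar V^n=V^{n+1}$, be the relative minimal model of the path space, whose differential is recalled in Section 7. Denote by $\mathcal F\subset\End_B(\mathbf P)$ the differential ideal of operators of finite rank. These are the operators with image in $B\otimes W$ for some finite dimensional $W\subset\land\bar V$.

\head{Theorem C.} {\sl For $k=\mathbb Q$, the projection of differential graded algebras
$$\End_B(\mathbf P)\longrightarrow\End_B(\mathbf P)/\mathcal F$$
induces in cohomology the morphism of algebras $\iota:\bH_{-*}(LM)\to\RH_{-*}(LM)$.}

\vspace{3mm}
Our proofs use the cone of a morphism from the cochains to the chains of the path space. Cones of this kind are studied in \cite{Ef}, \cite{GGV} and \cite{RTW}, and Naef and Safronov \cite{NS} describe the loop coproduct as a secondary operation on local systems. What we add is that this morphism factors through the constant sheaf on the diagonal of $M\times M$, which is not a local system. The Goresky--Hingston product then becomes a composition of morphisms of sheaves, and an exact functor carries it to the Yoneda product.

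We do not compare Batalin--Vilkovisky operators, and the comparison with Floer theory is made over fields only. Some hypothesis on $\pi_1(M)$ is needed: $\mathbb RP^3$ and $S^3$ have equivalent rational cochain algebras but different loop homology.

The paper has two parts, the first geometric and the second algebraic.

\vspace{3mm}
Part 1 - The Goresky--Hingston product as a composition

\vspace{1mm}
2. Preliminaries on sheaves and local systems

3. A sheaf description of the Goresky--Hingston product

\vspace{3mm}
Part 2 - The isomorphism $\RH_*(LM)\cong\HHs^{-*}(A,A)$

\vspace{1mm}
4. Hochschild cohomology and local systems

5. Proof of Theorem B

6. Proof of Theorem A

7. A Sullivan model for Rabinowitz loop homology

\section{Preliminaries on sheaves and local systems}

\subsection{Conventions}

Until Section 7 all functors are derived. We write $\Hom(F,G)$ for the graded module of morphisms of all degrees, and $\End(F)=\Hom(F,F)$.

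Our operations are natural multilinear maps of graded modules, and the Koszul signs produced by permuting graded symbols are left implicit. In particular, a product of non-zero degree is regarded as a product of degree zero on the shifted module, by the Koszul rule. The symbol $\doteq$ denotes equality up to one further sign that does not depend on the classes involved. Such a sign comes from an orientation or from rotating a triangle, and it is removed at the end by rescaling.

\subsection{Sheaves on $M\times M$}

Put $X=M\times M$, and let $\Delta$ denote both the diagonal map and its image. Let $\mathcal S$ be the derived $\infty$-category of sheaves of $k$-modules on $X$, and let $\Loc\subset\mathcal S$ be the full subcategory of locally constant objects. We use the following standard facts (\cite{KS}; \cite{Lu}, Appendix A).

\begin{itemize}
\item $\Loc$ is the category of functors from the homotopy type of $X$ to $\mathsf D(k)$, that is, of modules over $C_*(\Omega X)$. It is closed under limits and colimits in $\mathcal S$. The inclusion therefore has an exact left adjoint $\ell:\mathcal S\to\Loc$.

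\item The global sections functor $\Gamma$ commutes with direct sums. For $W\in\mathsf D(k)$, with constant sheaf $W_X$, Verdier duality gives
\begin{equation}\label{verdier}
\Hom(F,W_X[2m])=\Hom_k(\Gamma F,W)\,.
\end{equation}

\item Let $D=\Delta_*k$. Then $\Hom(D,F)=H^*_\Delta(X;F)$ is cohomology with supports in $\Delta$, and $\End(D)=H^*(M)$. The Thom class $\tau\in\Hom^m(D,k)$ restricts to the Euler class $e\in H^m(M)$. The cup product with $\tau$ is a morphism $D\otimes G\to\sHom(D,G)[m]$, which is an isomorphism when $G\in\Loc$.
\end{itemize}

For a space $Y$ over $X$, let $\cC(Y)$ be the sheaf $U\mapsto C^*(Y|_U)$. For a map $Z\to Y$, let $\cC(Y,Z)$ be the fibre of $\cC(Y)\to\cC(Z)$. We write $H^*(Y,Z)$ for its cohomology and $H^*_\Delta(Y,Z)$ for its cohomology with supports in $\Delta$.

\subsection{The path space}

Let $\Pi=M^{[0,1]}\to X$ be the endpoint fibration, so that $\Pi|_\Delta=LM$. Put $Q=\cC(\Pi)$. Let $\mathcal P$ be the local system of chains on the fibres of $\Pi$, and put
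$$P=\mathcal P[m]\,,\qquad\Lambda=\Delta^*\mathcal P\,.$$
The constant paths $M\subset\Pi$ give a restriction morphism $a:Q\to D$. They also give a section $k\to\Lambda$. By the Thom isomorphism $\Hom(D,P)=H^*(M;\Lambda)$, this section is a morphism $b:D\to P$. We complete $a$ and $b$ to triangles
$$\oQ\to Q\stackrel{a}{\to}D\stackrel{\alpha}{\to}\oQ[1]\,,\qquad D\stackrel{b}{\to}P\to\oP\stackrel{\beta}{\to}D[1]\,.$$
Thus $\oQ=\cC(\Pi,M)$.

\head{Lemma 1.} {\sl For $G\in\Loc$ we have $\Hom(G,\oQ)=0$ and $\Hom(\oP,G)=0$. Consequently $b$ identifies $\ell D$ with $P$, and $\Gamma(a)$ and $\Gamma(b)$ are isomorphisms.}

\head{Proof.} The fibres of $\Pi$ are the homotopy fibres of $\Delta$. Hence $Q$ and $\mathcal P$ are the right and left Kan extensions of the constant system $k$ along $\Delta$, with counit and unit given by the constant paths. So $a$ and $b$ induce isomorphisms
$$\Hom(G,Q)=\Hom_M(\Delta^*G,k)=\Hom(G,D)\,,$$
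$$\Hom(P,G)=H^{*-m}(M;\Delta^*G)=\Hom(D,G)\,.$$
Taking $G=k$ in the first line shows that $\Gamma(a)$ is an isomorphism. Taking $G=W_X$ in the second and using (\ref{verdier}) does the same for $\Gamma(b)$.\finproof

\subsection{Duality}

Put $F'=\sHom(F,k[m])$, and write $f'$ for the transpose of a morphism $f$. Then
$$D'=D\,,\qquad P'=Q\,,\qquad b'=a\,,\qquad\oP{}'=\oQ\,.$$
Since $D=D'$, transposition is a bijection $\Hom(F,D)\cong\Hom(D,F')$. Evaluation gives a morphism, natural in $F$ and in $G$,
$$\kappa:F'\otimes G\longrightarrow\sHom(F,G)[m]\,.$$
For $F=D$ it is the cup product with $\tau$. If $c\in H^*(X;F'\otimes D)$, then the transpose of $\kappa(c)\in\Hom(F,D)$ is $\tau\cup c\in\Hom(D,F')$, since both are adjoint to the same pairing of $F$ with $D$.

For $g\in\Hom(D,F)$ and $c\in H^*(X;D\otimes G)$, we put $g\times c=(g\otimes1)c$. This class lies in $H^*_\Delta(X;F\otimes G)$, because $D\otimes G$ is supported on $\Delta$. It is the usual product of a class supported on $\Delta$ with a class defined near $\Delta$. The product in the other order is defined in the same way.

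Now let $f\in\Hom(F,D)$ and $g\in\Hom(D,G)$. The composite $g\circ f$ is the image of a section of $\sHom(D,G)\otimes\sHom(F,D)$, a sheaf supported on $\Delta$. So it has a canonical lift to $H^*_\Delta(X;\sHom(F,G))$, natural in $F$ and $G$. By naturality of $\kappa$, this lift satisfies
\begin{equation}\label{comp}
g\circ f\doteq\kappa(f'\times c)\ \text{ if } g=\kappa(c)\,,\qquad g\circ f\doteq\kappa(c\times g)\ \text{ if } f=\kappa(c)\,.
\end{equation}

\section{A sheaf description of the Goresky--Hingston product}

\subsection{Loops as pairs of paths}

Let $E=\Pi\times_X\Pi$ be the space of pairs $(p,q)$ of paths with the same origin and the same end. The map $(p,q)\mapsto p\bar q$, where $\bar q$ is the reversed path, identifies $E$ with $LM$. Let $E_0$ be the subspace where $p$ is constant and $E_1$ the subspace where $q$ is constant. Both lie over $\Delta$, both are copies of $\Pi|_\Delta$, and both inclusions in $E$ are homotopy equivalences. Their intersection is $M$.

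For $u\in H^*(LM)=H^*(E)$, we write $u_0$ and $u_1$ for the restrictions to $E_0$ and $E_1$. As classes on $\Pi|_\Delta$, $u_1$ is $u$, and $u_0$ is the pullback of $u$ by the reversal of loops. Evaluation at the base point gives a splitting $H^*(LM)=H^*(LM,M)\oplus H^*(M)$. We call the classes of the first summand {\sl relative}. Every class of degree one is relative, since $H^1(M)=0$.

Define $J:LM\times[0,1]\to E$ by $J(\gamma,t)=(\gamma|_{[0,t]},\overline{\gamma|_{[t,1]}})$. It is a homotopy equivalence, and it maps $LM\times\{i\}$ homeomorphically onto $E_i$. Pulling back by $J$ and integrating over $[0,1]$ gives isomorphisms
\begin{equation}\label{J}
H^{j+1}(E,E_0\sqcup E_1)\cong H^j(LM)\,,\qquad H^{j+1}(E,E_0\cup E_1)\cong H^j(LM,M)\,.
\end{equation}
Under the first of these, the connecting homomorphisms from $H^j(E_0)$ and $H^j(E_1)$ send $u_0$ and $u_1$ to $\pm u$.

Since $\Omega M$ has finite type, the K\"unneth formula identifies the square formed by $\cC(E)$, $\cC(E_1)$, $\cC(E_0)$ and $\cC(M)$ with the left-hand square below. The morphism $\kappa$ maps it to the right-hand square, shifted by $m$.
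\begin{equation}\label{squares}
\begin{array}{ccc}
Q\otimes Q&\to&Q\otimes D\\
\downarrow&&\downarrow\\
D\otimes Q&\to&D\otimes D
\end{array}
\qquad\qquad
\begin{array}{ccc}
\sHom(P,Q)&\to&\sHom(P,D)\\
\downarrow&&\downarrow\\
\sHom(D,Q)&\to&\sHom(D,D)
\end{array}
\end{equation}
At the lower right corner $\kappa$ is $e:D\to D[m]$. At the other three corners it is an isomorphism, by the K\"unneth and Thom isomorphisms.

The total fibres of the two squares are $\oQ\otimes\oQ=\cC(E,E_0\cup E_1)$ and $\mathcal H=\sHom(\oP,\oQ)[m]$. Forgetting the lower right corner gives a morphism $\rho$, and the composite
$$\cC(E,E_0\cup E_1)\stackrel{\kappa}{\longrightarrow}\mathcal H\stackrel{\rho}{\longrightarrow}\cC(E,E_0\sqcup E_1)$$
is the natural map. By (\ref{J}), we regard $\rho$ as a map $H^{j+1}(X;\mathcal H)\to H^j(LM)$.

\head{Lemma 2.} {\sl The map $\rho$ is injective for $j=0$ and for $j\geq2$. For every $j$, it maps the image of $\kappa$ injectively into $H^j(LM,M)$.}

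\head{Proof.} The fibre of $\rho$ is $D[m-2]$, so the kernel is a quotient of $H^{j+m-1}(M)$. This group is zero for $j\geq2$. For $j=0$ it is $H_1(M)=0$. The composite $\rho\kappa$ is the inclusion of $H^j(LM,M)$ in $H^j(LM)$, which gives the second statement.\finproof

\subsection{The extended product}

By the Thom isomorphism, the pair $(\Pi,M)$ has an exact sequence
$$H^{j+m-1}(M)\to H^{j+m}_\Delta(\Pi,M)\to H^j(LM)\to H^{j+m}(M)\,,$$
in which the last map is $u\mapsto e\cup u|_M$. Its kernel is $\oH^j(LM)$. So for $u\in\oH^j(LM)$ the class $\tau\cup u$ has a lift
$$\tilde u\in H^{j+m}_\Delta(\Pi,M)=\Hom^{j+m}(D,\oQ)\,.$$
For $j\neq1$ the lift is unique. For $j=1$ we take the product of $\tau$ with the relative class $u$. Thus $\tilde u=\tau\cup u$ for every relative class $u$.

Let $u,v\in\oH^*(LM)$. We call a class $z\in H^*_\Delta(E,E_0\sqcup E_1)$ {\sl admissible} if its images in $H^*_\Delta(E,E_0)$ and $H^*_\Delta(E,E_1)$ are $\tilde u_1\times v_0$ and $u_1\times\tilde v_0$. The signs are normalized so that both of these lift $\tau\cup(u_1\times v_0)\in H^*_\Delta(E)$.

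\head{Lemma 3.} {\sl Admissible classes exist. Their images in $H^{|u|+|v|+m-1}(LM)$ under (\ref{J}) all have the same relative component.}

\head{Proof.} Existence follows from the Mayer--Vietoris sequence, because the two prescribed classes have the same image in $H^*_\Delta(E)$.

The difference of two admissible classes vanishes in $H^*_\Delta(E,E_1)$, so it is the coboundary of a class $c\in H^*(E_0)$. It also vanishes in $H^*_\Delta(E,E_0)$, so $c$ is the restriction of a class of $H^*_\Delta(E)$. That class is a multiple of $\tau$. Hence the image of the difference in $H^*(LM)$ has the form $e\cup w$ with $w\in H^*(LM)$.

It remains to see that $e\cup w=0$ when $|w|>0$, a fact that goes back to Tamanoi \cite{Ta}. The class $\tau\cup(w_1\times1)$ on $E$ restricts to $e\cup w$ on $E_1$ and to $e\cup w|_M$ on $E_0$. The latter is zero for degree reasons, and both inclusions are homotopy equivalences. So the difference is a scalar multiple of $e$, and lies in the summand $H^m(M)$.\finproof

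We define $u\circledast v\in H^*(LM,M)$ to be this relative component. It agrees with the two products in the literature, as follows.

\vspace{2mm}\noindent{\sl The product of Goresky and Hingston.} If $u$ and $v$ are relative, their product is by definition the image of $\tau\cup(u_1\times v_0)\in H^*_\Delta(E,E_0\cup E_1)$ under (\ref{J}) (\cite{GH}, Section 9; \cite{NRW}). The image of this class in $H^*_\Delta(E,E_0\sqcup E_1)$ is admissible.

\vspace{2mm}\noindent{\sl The extension of Cieliebak, Hingston and Oancea.} In \cite{CHO2}, Section 2.2, the coproduct of a Morse chain counts the pairs $(\gamma,t)$ with $\gamma(t)=f^t(\gamma(0))$, and cuts $\gamma$ at time $t$. Here $f^t$ is the time one flow of a small vector field $\xi^t$. Intersection with the graphs of the maps $f^t$ represents the Thom class by a cocycle $\tau_\xi$ on $X\times[0,1]$, supported near the diagonal. The dual product is therefore obtained from the cocycle
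$$\tau_\xi\cup(u_1\times v_0)\quad\text{on }E\times[0,1]\,,$$
by pulling back along $(\gamma,t)\mapsto(J(\gamma,t),t)$ and integrating over $[0,1]$.

On the constant paths, $\tau_\xi$ at $t=0$ counts the zeros of $\xi^0$. A Morse cocycle $u$ of the reduced complex vanishes on this $0$-cycle. So at $t=0$ the cocycle $\tau_\xi\cup u_1$ vanishes on $M$ and defines a lift of $\tau\cup u_1$. This lift is $\tilde u_1$: by uniqueness if $|u|\neq1$, and by choosing $u$ to vanish on the constant loops if $|u|=1$. The same holds for $v_0$ at $t=1$. Thus the displayed cocycle vanishes on $E_0\times\{0\}$ and on $E_1\times\{1\}$, and its class is admissible. Finally, their product takes relative values, since their coproduct vanishes on $[M]$ when $H_1(M)=0$ (\cite{CHO2}, Introduction). By Lemma 3 it is our product $\circledast$.

\subsection{The product as a composition}

For $u\in\oH^j(LM)$, define two morphisms of degree $j+m$,
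$$u^\sharp=\tilde u_0:D\to\oQ\,,\qquad u^\flat:\oP\to D\quad\text{with }(u^\flat)'=\tilde u_1\,.$$
The image of $u^\sharp$ in $\Hom(D,Q)$ is $\kappa(u_0)$, and the image of $u^\flat$ in $\Hom(P,D)$ is $\kappa(u_1)$. If $u$ is relative, then $u^\sharp$ and $u^\flat$ are themselves the images under $\kappa$ of the relative classes $u_0\in H^*(X;D\otimes\oQ)$ and $u_1\in H^*(X;\oQ\otimes D)$.

By Lemma 1, $\Hom(Q,\oQ)=\Hom(P,\oQ)=0$. So composition with $\alpha$ and $\beta$ gives bijections
\begin{equation}\label{bij}
\End(\oQ)\stackrel{\cong}{\longrightarrow}\Hom(D,\oQ)\stackrel{\cong}{\longrightarrow}\Hom(\oP,\oQ)\,.
\end{equation}
Let $s(u)\in\End^{j+m-1}(\oQ)$ be the unique element with $s(u)\,\alpha=u^\sharp$.

\head{Theorem 1.} {\sl Let $u,v\in\oH^*(LM)$ satisfy $|u|+|v|+m\geq3$. Then
$$s(v)\,s(u)\doteq s(u\circledast v)\,.$$}

\noindent{\bf Proof.} We first show that, for every $u\in\oH^*(LM)$,
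\begin{equation}\label{one}
\alpha\,u^\flat\doteq u^\sharp\beta\,.
\end{equation}
By (\ref{squares}), $\rho(\alpha\,u^\flat)$ and $\rho(u^\sharp\beta)$ are the images of $u_1$ and $u_0$ under the two connecting homomorphisms. Hence
$$\rho(\alpha\,u^\flat)\doteq u\doteq\rho(u^\sharp\beta)\,.$$
If $|u|\neq1$, Lemma 2 gives (\ref{one}). If $|u|=1$, then $u$ is relative, and naturality of $\kappa$ gives
$$\alpha\,u^\flat\doteq\kappa\bigl((1\otimes\alpha)u_1\bigr)\,,\qquad u^\sharp\beta\doteq\kappa\bigl((\beta'\otimes1)u_0\bigr)\,.$$
Both sides of (\ref{one}) then lie in the image of $\kappa$, and Lemma 2 applies again.

Next we show that
\begin{equation}\label{two}
v^\sharp u^\flat\doteq(u\circledast v)^\sharp\beta\,.
\end{equation}
The composite $v^\sharp u^\flat$ factors through $D$, so it has a canonical lift to $H^*_\Delta(X;\mathcal H)$. Apply (\ref{comp}) to its images in the cohomology with supports of $\sHom(\oP,Q)$ and of $\sHom(P,\oQ)$. These images are
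$$\kappa(v_0)\,u^\flat\doteq\kappa(\tilde u_1\times v_0)\qquad\text{and}\qquad v^\sharp\,\kappa(u_1)\doteq\kappa(u_1\times\tilde v_0)\,,$$
with the same sign, as both lift $\kappa(v_0)\kappa(u_1)$. So, up to that sign, $\rho$ sends the lift to an admissible class. Therefore the relative component of $\rho(v^\sharp u^\flat)\in H^{|u|+|v|+m-1}(LM)$ is $u\circledast v$.

The other component lies in $H^{|u|+|v|+m-1}(M)$, which is zero unless $|u|+|v|=1$. In that case one of $u$, $v$ has degree one and is relative. Then (\ref{comp}), with $F=\oP$ and $G=\oQ$, shows that $v^\sharp u^\flat$ is in the image of $\kappa$, and the other component vanishes by Lemma 2. In all cases
$$\rho(v^\sharp u^\flat)\doteq u\circledast v\doteq\rho\bigl((u\circledast v)^\sharp\beta\bigr)\,.$$
This class has degree at least $2$, so Lemma 2 gives (\ref{two}).

Combining (\ref{one}) and (\ref{two}), we obtain
$$s(v)s(u)\,\alpha\beta=s(v)\,u^\sharp\beta\doteq s(v)\,\alpha\,u^\flat=v^\sharp u^\flat\doteq s(u\circledast v)\,\alpha\beta\,.$$
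The theorem follows from (\ref{bij}).\finproof

\section{Hochschild cohomology and local systems}

\subsection{The Tate object}

Define $\widehat P\in\Loc$ by the triangle
\begin{equation}\label{tate}
Q\stackrel{ba}{\longrightarrow}P\longrightarrow\widehat P\longrightarrow Q[1]\,.
\end{equation}
By Lemma 1, this is obtained by applying $\ell$ to the triangle that defines $\oQ$. In particular $\widehat P=\ell\oQ[1]$.

The endomorphism algebra of the constant sheaf $k$ is $R=C^*(X)$, so $\Gamma$ takes values in $\mathsf D(R)$. As $E_\infty$-algebras we have $R\simeq A\otimes A$, and restriction to the diagonal is the multiplication. This identifies $\mathsf D(R)$ with $\mathsf D(A^e)$, and $\Gamma(D)$ with the bimodule $A$. By Lemma 1, $\Gamma(P)\cong A$ as well.

The next statement is a form of Koszul duality; compare \cite{DGI}.

\head{Theorem 2.} {\sl There are isomorphisms of algebras
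$$\End(P)\cong\HH^*(A,A)\,,\qquad\End(\widehat P)\cong\HHs^*(A,A)\,.$$
Restriction to $P$ is a bijection $\End(\widehat P)\to\Hom(P,\widehat P)$. Under these identifications, the canonical map $\HH^*\to\HHs^*$ is induced by $P\to\widehat P$.}

\head{Proof.} Let $\mathcal K\subset\Loc$ be the localizing subcategory generated by the compact object $k$. Then $\Gamma$ restricts to an equivalence $\mathcal K\to\mathsf D(R)$. Every $F\in\Loc$ lies in a triangle $F_1\to F\to F_2$ with $F_1\in\mathcal K$ and $\Gamma F_2=0$.

Since $X$ is 1-connected, a local system with bounded cohomology is a finite extension of constant sheaves. Suppose that the cohomology of $G\in\Loc$ is bounded above. Then $G$ is the limit of its truncations $\tau^{\geq-n}G$, so $\Hom(F_2,G)=0$ by (\ref{verdier}). Hence
$$\Hom(F,G)=\Hom(F_1,G)=\Hom_R(\Gamma F_1,\Gamma G)=\Hom_R(\Gamma F,\Gamma G)\,.$$
This applies to $G=P$ and $G=k$. So $\Gamma$ is an equivalence from the thick subcategory $\thick(P,k)$ to $\thick(A,A^e)$, and it takes $\thick(k)$ to $\Perf(A^e)$. This gives the first isomorphism. It also identifies $\HHs^*(A,A)$ with the endomorphisms of $P$ in $\thick(P,k)/\thick(k)$.

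The object $P$ is compact in $\Loc$, because $\Hom(P,G)=H^{*-m}(M;\Delta^*G)$. By Neeman's theorem (\cite{Ne}, Theorem 2.1), the quotient of the compact objects by $\thick(k)$ embeds fully faithfully in $\Loc/\mathcal K$. Therefore
$$\HHs^*(A,A)=\End_{\Loc/\mathcal K}(P)\,.$$

Now $Q$ is the colimit of its truncations $\tau^{\leq n}Q$, which are bounded, so $Q\in\mathcal K$. Also $\Gamma\widehat P=0$ by Lemma 1, so $\widehat P$ is right orthogonal to $\mathcal K$. Thus $P\to\widehat P$ is the localization of $P$ away from $\mathcal K$, and
$$\End_{\Loc/\mathcal K}(P)=\End(\widehat P)=\Hom(P,\widehat P)\,.$$
\finproof

\head{Lemma 4.} {\sl The algebra $\HHs^*(A,A)$ is graded commutative.}

\head{Proof.} Since $A$ is perfect over $k$, the bimodule $A^e\otimes_AA^e$ is perfect. So $\thick(A,A^e)$ is closed under $\otimes_A$, and $\Perf(A^e)$ is a two-sided ideal in it. The quotient is a monoidal triangulated category with unit $A$. The graded endomorphism algebra of the unit of such a category is graded commutative \cite{SA}.\finproof

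\subsection{The loop product}

By Lemma 1 and Poincar\'e duality with local coefficients,
$$\End^i(P)=H^i(M;\Lambda)\cong H_{m-i}(M;\Lambda)=\bH_{-i}(LM)\,.$$
By (\ref{squares}), we also have $\Hom^i(P,Q)=H^{i-m}(E)=H^{i-m}(LM)$. The first assertion of the next lemma is known; see for instance \cite{Ma}.

\head{Lemma 5.} {\sl Under these identifications, composition in $\End(P)$ is the loop product, and the identity is $[M]$. For $f\in\Hom(P,Q)$ and $x\in\End(P)$ we have $\langle f\circ x,[M]\rangle\doteq\langle f,x\rangle$.}

\head{Proof.} A section $x$ of $\Lambda$ defines an endomorphism of $\mathcal P$, which attaches the loop $x(p(0))$ at the origin of a path $p$. Its value on the constant paths is $x$, so it is the endomorphism that corresponds to $x$. Composition is therefore the cross product, followed by restriction to the diagonal and by the Pontryagin product $\Lambda\otimes\Lambda\to\Lambda$. Poincar\'e duality turns restriction to the diagonal into the cap product with the Thom class. The result is the definition of the loop product.

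The cohomology class $f$ is the morphism $\Lambda\to k$ on $M$ that is adjoint to $a\circ f$. Both pairings in the statement are the integral over $M$ of the composite
$$k\longrightarrow\Lambda\stackrel{\Delta^*x}{\longrightarrow}\Lambda\stackrel{f}{\longrightarrow}k\,,$$
whose first arrow is given by the constant loops.\finproof

\section{Proof of Theorem B}

Lemma 5 and Theorem 2 define the isomorphism of algebras $\Phi$. Applying $\Hom(P,-)$ to (\ref{tate}) gives an exact sequence
$$\cdots\to H^{i-m}(LM)\to\bH_{-i}(LM)\stackrel{\Phi}{\to}\HHs^i(A,A)\stackrel{\partial}{\to}H^{i-m+1}(LM)\to\cdots$$

The first map goes from $H^{i-m}(LM)$ to $H_{m-i}(LM)$, so it vanishes unless $i=m$. Let $f\in\Hom^m(P,Q)$ correspond to $1\in H^0(LM)$. By (\ref{squares}), $afb\doteq e$ in $\End(D)$. Hence $(baf)\,b\doteq b\,e$, which is the image of $e$ in $H^m(M;\Lambda)$. Its Poincar\'e dual is $\chi$ times the class of a constant loop. So the first map is $\pm\varepsilon$, and we obtain a short exact sequence
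$$0\to\overline{\bH}_{-i}(LM)\stackrel{\Phi}{\to}\HHs^i(A,A)\stackrel{\partial}{\to}\oH^{i-m+1}(LM)\to0\,.$$

For $u\in\oH^*(LM)$, put
$$\sigma(u)=\ell(s(u))\in\End(\widehat P)=\HHs^*(A,A)\,.$$
Up to a shift, the restriction of $\sigma(u)$ to $P$ is $\ell(u^\sharp):P\to\ell\oQ$. So $\partial\sigma(u)$ is, up to sign, the morphism $f:P\to Q$ with $fb=\kappa(u_0)$. By (\ref{squares}), this morphism is $u$. Thus $\partial\sigma(u)\doteq u$, which proves a).

Since $\ell$ is a functor, Theorem 1 and Lemma 4 give $\sigma(u)\sigma(v)\doteq\sigma(u\circledast v)$ when $|u|+|v|+m\geq3$. After replacing $\sigma$ by $-\sigma$ if necessary, this is an equality. Relative classes have positive degree, so the condition always holds for them. This proves b).

Finally, put $\tr(y)=\pm\langle\partial y,[M]\rangle$. It vanishes on the image of $\Phi$. It also vanishes on $\sigma(u)\sigma(v)$, because $u\circledast v$ is relative; in the case excluded from b), it vanishes there for degree reasons. The map $\partial$ commutes with right composition by $\End(P)$. By Lemma 5,
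$$\tr(\sigma(u)\Phi(x))\doteq\langle u\circ x,[M]\rangle\doteq\langle u,x\rangle\,.$$
A suitable choice of the sign in $\tr$ gives c).\finproof

\section{Proof of Theorem A}

In this section $k$ is a field. Besides the sequence (\ref{les}), we use the following results of Cieliebak, Hingston and Oancea.

\begin{itemize}
\item[(R1)] The algebra $\RH_*(LM)$ is graded commutative and Frobenius. That is, it has a linear form $\tr$ such that $\tr(xy)$ is a perfect pairing between $\RH_i(LM)$ and $\RH_{1-2m-i}(LM)$ (\cite{CHO1}, Theorem 1.2).

\item[(R2)] If $m\geq3$ and $H_1(M)=0$, there is a canonical splitting
$$\RH_*(LM)=\overline{\bH}_*(LM)\oplus\oH^{1-m-*}(LM)$$
that presents $\RH_*(LM)$ as the double of $\overline{\bH}_*(LM)$. The summands are subalgebras, with the loop product and the extended product $\circledast$. They are isotropic for the Frobenius pairing, which pairs them by the Kronecker pairing (\cite{CHO1}, Theorem 1.5 and the discussion following it; \cite{CO}).

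\item[(R3)] For every $m$, there is a multiplicative map from $(H^*(LM,M),\circledast)$ to $\RH_{1-m-*}(LM)$ whose composite with $\pi$ is the inclusion (\cite{CHO2}, Theorem 1.1 and the Introduction).
\end{itemize}

\subsection{The case $m\geq3$}

Let $\widehat\Phi$ be $\Phi$ on the first summand of (R2) and $\sigma$ on the second. By Theorem B, it is a linear isomorphism, it is multiplicative on each summand, and it preserves the pairings. If the conventions for $\circledast$ or for the Kronecker pairing differ by an overall sign, we first rescale $\sigma$ or $\tr$ by $-1$.

On each side consider the trilinear form $\tr(xyz)$. It is graded symmetric, by (R1) and Lemma 4. Among three elements, each taken from one of the summands, two lie in the same summand. So this form is determined by the products on the summands and by the pairing. Consequently
$$\tr\bigl(\widehat\Phi(x)\widehat\Phi(y)\widehat\Phi(z)\bigr)=\tr(xyz)=\tr\bigl(\widehat\Phi(xy)\widehat\Phi(z)\bigr)$$
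for all $x$, $y$, $z$. The pairing is perfect, since $H_*(LM)$ has finite type. Hence $\widehat\Phi(xy)=\widehat\Phi(x)\widehat\Phi(y)$.

Thus $\widehat\Phi$ is an isomorphism of Frobenius algebras, and the square of Theorem A commutes by construction.

\subsection{The sphere $S^2$}

Here (R2) is not available. We show instead that both algebras are the same localization of $\bH_*=\bH_*(LS^2)$. The algebra $A$ is equivalent to $k[x]/(x^2)$ with $|x|=2$. There is an exact sequence of bimodules
$$0\to A[-4]\to A^e[-2]\to A^e\to A\to0\,,$$
whose first two maps are given by $x\otimes1+1\otimes x$ and $x\otimes1-1\otimes x$. It defines a class $t\in\HH^{-2}(A,A)=\bH_2$ with perfect cone, so $t$ is invertible in $\HHs^*(A,A)$. The resulting periodic resolution shows that $\bH_0$ is spanned by $1$ and $xt$. In particular $\bH_0$ is a finite dimensional local algebra.

By Theorem B, $\bH_j\to\HHs^{-j}(A,A)$ is bijective for $j\geq0$. Therefore $\HHs^{-*}(A,A)=\bH_*[t^{-1}]$, and $t:\bH_j\to\bH_{j+2}$ is bijective for $j\geq0$. Moreover $t^{-2}=\sigma(w)$ for some $w\in H^3(LM)=H^3(LM,M)$, and $w$ is not nilpotent for $\circledast$.

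Now consider $\RH_*=\RH_*(LS^2)$. By (\ref{les}), $\iota:\bH_j\to\RH_j$ is bijective for $j\geq0$. By (R1), the map $t:\RH_{j-2}\to\RH_j$ is the transpose of $t:\RH_{-3-j}\to\RH_{-1-j}$, so it is bijective for $j\leq-3$. By (R3), $w$ gives an element $\omega\in\RH_{-4}$ that is not nilpotent. For every $n$ we then have
$$(t^2\omega)^n\,\omega=t^{2n}\,\omega^{n+1}\neq0\,.$$
So $t^2\omega$ is not nilpotent in the local algebra $\RH_0=\bH_0$, and it is a unit. Hence $t$ is invertible in $\RH_*$, and $\RH_*=\bH_*[t^{-1}]$. The localization of $\Phi$ is the required isomorphism $\widehat\Phi$. This completes the proof of Theorem A.\finproof

\section{A Sullivan model for Rabinowitz loop homology}

Let $k=\mathbb Q$. The differential of $\mathbf P=\land V\otimes\land V'\otimes\land\bar V$ is given on $\bar V$, by induction on the degree, by
$$d\bar v=v'-v-\sum_{n\geq1}\frac{(Sd)^n}{n!}(v)\,.$$
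Here $S$ is the derivation with $Sv=Sv'=\bar v$ and $S\bar v=0$ (\cite{FHT}, Section 15(c)). The module $\mathbf P$ is a semifree resolution of $\land V$ over $B=\land V\otimes\land V'$. The argument below follows Vogel's construction of Tate cohomology \cite{Go}.

\head{Proof of Theorem C.} The algebra $\land V$ is quasi-isomorphic to $A$. So $\HH^*(A,A)$ is the cohomology of $\End_B(\mathbf P)$, and $\HHs^*(A,A)$ is the endomorphism algebra of $\mathbf P$ in $\mathsf D(B)/\Perf(B)$. By Theorem A, it suffices to identify the latter with $H^*(\End_B(\mathbf P)/\mathcal F)$.

Consider the differential graded category of semifree $B$-modules, modulo the ideal of maps whose image lies in a finitely generated submodule. Perfect modules are contractible in it. So morphisms with perfect cone become invertible in its homotopy category, and we obtain a morphism of algebras
$$\theta:\End_{\mathsf D(B)/\Perf(B)}(\mathbf P)\longrightarrow H^*(\End_B(\mathbf P)/\mathcal F)\,,$$
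compatible with the maps from $H^*(\End_B(\mathbf P))$.

By minimality, $\mathbf P_n=B\otimes(\land\bar V)^{\leq n}$ is a finite semifree submodule of $\mathbf P$. A morphism from a perfect module to $\mathbf P$ factors through some $\mathbf P_n$ in $\mathsf D(B)$. Hence the projections $\mathbf P\to\mathbf P/\mathbf P_n$ are cofinal among the morphisms out of $\mathbf P$ with perfect cone. The source of $\theta$ is therefore
$$\operatorname*{colim}_n\,H^*\bigl(\Hom_B(\mathbf P,\mathbf P/\mathbf P_n)\bigr)=H^*\Bigl(\End_B(\mathbf P)\Big/\bigcup_n\Hom_B(\mathbf P,\mathbf P_n)\Bigr)\,.$$
The union is $\mathcal F$. Both this identification and $\theta$ send a cycle $\mathbf P\to\mathbf P/\mathbf P_n$ to the class of any $B$-linear lift $\mathbf P\to\mathbf P$. So $\theta$ is bijective.\finproof

\head{Example.} Let $M=S^m$ with $m$ odd. Then $\mathbf P=\land(x,x')\otimes\mathbb Q[\bar x]$, with differential $(x'-x)\,\partial/\partial\bar x$. The operator $t=\partial/\partial\bar x$ is a cycle, and $\bH_*(LM)=\land(x)\otimes\mathbb Q[t]$. Integration in $\bar x$ is inverse to $t$ up to an operator of rank one. It follows that
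$$\RH_*(LS^m)=\land(x)\otimes\mathbb Q[t,t^{-1}]\,.$$
The Goresky--Hingston algebra is the subalgebra spanned by the elements $t^{-n}$ and $xt^{-n}$ with $n\geq2$.

\end{document}
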